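# Algorithmic classification of tight contact structures on closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that lists, without repetition, the isotopy classes of tight contact structures on any closed oriented hyperbolic 3-manifold. For these manifolds, tightness, isotopy of tight structures, and existence of a tight structure are therefore decidable. The main step is a computable bound on the stabilizations needed to compare Legendrian realizations of the 1-skeleton of a triangulation.

## 1. Introduction

All contact structures are positive and cooriented.

Massot [Ma] constructed universally tight contact structures with no Giroux torsion and vanishing Ozsváth–Szabó invariant. He also remarked that Seifert manifolds were the only class on which isotopy classes were well understood. Later work found tight structures with vanishing invariant on hyperbolic manifolds [BE], and tight structures with vanishing contact homology [Av]. Whether the spectral order detects tightness is asked in [KMVW]. Behind these results lies a basic question: can any finite procedure recognize and classify tight contact structures? We answer it for hyperbolic manifolds.

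**Theorem A.** *There is an algorithm which, given a triangulated closed oriented hyperbolic 3-manifold $M$, outputs exactly one representative of each isotopy class of tight contact structures on $M$.*

**Corollary B.** *For such $M$, with contact structures given by open books in $M$, one can decide whether a contact structure is tight, whether two tight structures are isotopic, and whether $M$ carries a tight structure.*

**Previous results.**

- Colin, Giroux and Honda [CGH] proved that a closed atoroidal manifold carries finitely many tight structures. Their method gives an upper bound (see also [BC]), but does not decide which candidates are tight or which are isotopic.
- Honda [H2] gave a classification algorithm for handlebodies with convex boundary.
- Wand [Wa] characterized tightness through open books, by a condition that ranges over arbitrarily many stabilizations.
- Tightness is decidable for once-punctured torus pages [Ba]. For four-holed sphere pages there are partial results [Pa].
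- Classifications are known for particular hyperbolic families, such as many surgeries on the figure-eight knot [CM].
- Dynnikov and Prasolov [DP] solved the isotopy problem for Legendrian links in the standard $S^3$.

To my knowledge, none of the three problems in Corollary B was known to be decidable. We give no useful running time, and we do not treat Seifert or toroidal manifolds.

**Method.** Make the 1-skeleton Legendrian. For bounded twisting, Honda's algorithm handles the complementary handlebody. We must bound the twisting needed along an isotopy, and we do so by induction, as in Newman's diamond lemma.

If a skeleton has many visible destabilizations, enough of them commute (§3). If it has few, almost all of its twisting lies along normal tori (§4); this is a local version of the prism analysis in [CGH]. Hyperbolicity then gives a second, slightly twisted copy of the skeleton that avoids these tori (§5). Keeping that copy fixed, the tori can be unwound at small cost (§6). These steps are combined in §7.

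## 2. Legendrian graphs

Fix $M$ and the 1-skeleton $G$ of its triangulation. A *cell structure* is a PL regular CW decomposition of $M$. A *spine* is a finite graph whose exterior is a handlebody, for example a 1-skeleton.

Constants $C$ and $O(1)$ depend only on the finite PL data under discussion, never on the contact structure or its twisting. They are computable from those data. Each comes from linear algebra, from a fixed local picture, or from PL objects whose existence we prove and which can therefore be found by search. The one compactness argument is made effective in §6.

We use the following standard facts [El, Gi1, H1, EH].

**(F1)** A convex sphere with connected dividing set bounds a unique tight ball. Any other convex surface with a contractible closed dividing curve has an overtwisted neighbourhood.

**(F2)** A nonisolating graph transverse to the dividing set of a convex surface can be made Legendrian. Each edge then has twisting $-\frac12$ times its number of crossings. An isotopy through such graphs gives a Legendrian isotopy, and removing a bigon is a destabilization. On a disk with at least two dividing arcs, a boundary-parallel dividing arc gives a bypass, and hence a destabilization of the boundary.

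### Positions

Give a graph $X\subset M$ a cooriented plane at each vertex, tangent to the incident edges. Give each edge a framing that agrees with these planes. When a graph is enlarged, we extend these choices.

A *position* of $X$ is a pair $(\xi,f)$, up to deformation. Here $\xi$ is a contact structure, and $f$ is an embedding of a neighbourhood of $X$ that is isotopic to the inclusion, makes $X$ Legendrian, and carries the vertex planes to $\xi$. The *weight* $w_e$ of an edge is minus its twisting, and we require $w_e\ge0$. Write $w$ for the total weight and $w_L$ for the weight of a subgraph $L$. A position is *loose* if its complement is overtwisted.

Let $P(X)$ be the graph of positions. Two positions are adjacent if one is a stabilization of the other, or if both are loose. They are *joined below $k$* if some path between them has $w\le k$ throughout.

Smoothly isotopic Legendrian tangles become Legendrian isotopic after stabilization, and the proof is constructive [FT, DG]. This applies to positions because the vertex germs are part of the data. Indeed, $\pi_1SO(2)\to\pi_1SO(3)$ is onto, so an isotopy can be made stationary near the vertices after composing with a contact isotopy. We draw two consequences.

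- $P(X)$ has one component for each tight isotopy class, and one more containing all overtwisted structures. The latter contains loose positions of weight zero.
- *Local principle.* An isotopy supported in one of finitely many fixed local pictures moves a position a distance $O(1)$.

In particular, conventions at vertices matter only up to distance $O(1)$. The same is true of moving a subdivision point past one full twist.

A position has a standard neighbourhood $N(X)$ with convex boundary. It consists of a fixed tight ball at each vertex and, for each edge, the handle
$$\big(D^2\times[0,w_e],\ \ker(\cos 2\pi h\,dx-\sin 2\pi h\,dy)\big).$$
We call $h$ the *height*. Vertical lines are Legendrian, and those on the boundary cross the dividing set twice per unit of height.

**Lemma 1 (imbalance).** *Suppose a disk in the exterior of $X$ runs once over an edge $a$, and otherwise over edges of total weight $k$, counted with multiplicity. Unless the position is loose, $a$ destabilizes to weight at most $k+O(1)$.*

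*Proof.* Make the disk convex. If $w_a$ is larger, there is a boundary-parallel dividing arc along $a$. Apply (F2) and repeat. ∎

**Lemma 2 (satellites).** *Isotope a graph $X'$ into $N(X)$ so that it meets the handles in vertical segments. Each position of $X$ then gives a position of $X'$. The weight of an edge is the sum of the weights of the handles it runs through, plus $O(1)$. Loose positions give loose positions, and adjacent positions give positions at distance $O(1)$.*

*Proof.* The vertical segments are Legendrian. Fix Legendrian realizations in the vertex balls once and for all. A stabilization changes the result only in a fixed local picture. ∎

If $X\subset X'$ and the isotopy fixes $X$, the satellite extends the original position. When subdividing a cell structure, we push each new edge towards the boundary graph of the smallest cell containing it. Its weight is then linearly bounded by the weights of that cell's edges.

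**Lemma 3 (filling).** *Let $V$ be a handlebody cut from the exterior of $X$ by disjoint disks, possibly none. Let $X'$ be obtained by adding edges in $V$ whose complement in $V$ is a handlebody. Let $w_\partial$ be the weight of the edges of $X$ adjacent to $V$.*

*(a) Every position of $X$ extends to $X'$ with new weight at most $Cw_\partial+O(1)$.*

*(b) Consider a path in $P(X)$ with $w_\partial\le k$, and extensions of its ends with new weight at most $k$. The path lifts to a path between these extensions with new weight at most $Ck+O(1)$.*

*The factor $C$ depends only on the part of $X'$ in and adjacent to $V$.*

*Proof.* Call an edge an *ear* if some disk in the exterior runs over it exactly once.

The two graphs define Heegaard splittings of $V$. These have a common stabilization, and two spines of one compression body differ by isotopy and edge slides [Sc]. A Heegaard stabilization adds an ear. A slide adds one ear and removes another. Contracting an edge amounts to slides followed by removal of a pendant edge. Thus $X'$ arises from $X$ by isotopies fixing $X$ and by adding and removing ears and pendant edges, with all disks in $V$. We check that (a) and (b) survive each operation.

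Suppose we add an ear $b$ with disk $D$. A push-off of the rest of $\partial D$ gives a *standard extension*, of linear weight by Lemma 2. Given another extension, make $D$ convex.

- If $D$ has a closed dividing curve, both extensions are loose, hence adjacent.
- Otherwise the number of dividing arcs is linear in the weights. By (F2), sweeping $b$ across $D$ joins the extension to the standard one with linear weight, leaving the other edges fixed.

A pendant edge can be shrunk, so its extensions are determined by its weight and are related by stabilization.

Thus any two extensions of one position are joined as required. To lift a stabilization, extend its lower end and stabilize. To lift an adjacency of loose positions, use standard extensions.

For a removal, first extend over the edge being removed, then apply the statement already proved, and restrict. ∎

In particular, Lemma 3 applies to any two nested spines.

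**Lemma 4.** *Let a spine $T$ contain isotopic copies $g,g'$ of $G$. For every $y\in P(T)$, the positions $y|g$ and $y|g'$ are joined in $P(G)$ below $C(w(y)+1)$.*

*Proof.* We may enlarge $T$ freely, by Lemma 3(a). An isotopy is a product of isotopies supported in balls, so assume $g'=\varphi(g)$ for one such $\varphi$. Choose a spine $s$ missing the ball and a spine $T_0\supset s\cup g$. Arrange that $T\supset T_0\cup\varphi(T_0)$.

Then $y|T_0$ and $\varphi^*(y|\varphi(T_0))$ extend the same position of $s$. Apply Lemma 3(b) and restrict to $g$. ∎

## 3. States with many destabilizations

Fix a cell structure and a position of its 1-skeleton. The faces give disks in the exterior. Take their boundaries Legendrian, vertical along the handles, and crossing the dividing set a bounded nonzero number of times near the vertices. Once made convex, the faces cut the exterior into balls, still called *cells*.

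A *state* is a position with convex faces for which every cell is tight. By (F1), it is determined by the weights and the dividing arcs, or *chords*, on the faces. Every choice of convex faces for a non-loose position is a state.

Let $\Gamma$ be the dividing circle of a cell, bounding the disks $R_\pm$. An *attaching arc* $(x,y,z)$ consists of an arc $xy$ in $R_+$ and an arc $yz$ in $R_-$. By [H2, §1.4], it carries a bypass inside the cell for exactly one cyclic order of $x,y,z$. Call such arcs *good*, and orient $\Gamma$ so that this order is positive.

Removing the bypass leaves a tight ball. Its dividing circle is obtained by cutting $\Gamma$ at $x,y,z$ and reassembling the three arcs in the opposite cyclic order. Attaching a bypass from outside along an arc that is not good leaves the ball tight. Along a good arc, the inner and outer bypasses form an overtwisted disk.

A *face move* pushes a face across a bypass in an adjacent cell. We use Honda's theorem in the following form. Its proof is unchanged when the disks cut the handlebody into several balls.

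**(F3)** [H2] A state is loose if and only if some sequence of face moves produces an overtwisted cell. Any two states of one non-loose position are related by face moves.

Let $d$ be good. A disjoint attaching arc is *interlocked* with $d$ if its three points lie in three different arcs of $\Gamma\setminus d$. These are exactly the arcs whose cyclic order reverses when the bypass of $d$ is removed. An arc that is good after the removal was good before. Hence an interlocked arc is good before the removal and not after it. Two disjoint good arcs have disjoint bypasses exactly when they are not interlocked.

Each cell meets each adjacent handle in a band. The vertical centre line of the band is a *strip*. A *spot* is a good subarc of a strip, through three consecutive crossings with $\Gamma$.

The bypass at a spot $s$ of a state $p$ destabilizes the edge. Call the resulting position $p_s$; it is well defined by (F1). To restore standard face boundaries, we remove one bigon along each adjacent face, which joins two neighbouring chord ends. This *reduction* changes the faces only near the heights of $s$. It produces either a state or an overtwisted cell.

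Number the crossings of a strip so that $x_ix_{i+1}$ lies in $R_+$ for odd $i$. Let $I_i$ be the positive arc of $\Gamma$ from the odd-numbered to the even-numbered end of this segment. Checking the two parities gives
$$x_ix_{i+1}x_{i+2}\text{ is not a spot}\iff I_{i+1}\subset I_i. \tag{1}$$

**Lemma 5.** *If $x$ is a stabilization of a non-loose position $y$, then $x$ has a state $p$ with a spot $s$ such that $p_s=y$.*

*Proof.* The neighbourhood of $x$ lies in that of $y$, and the layer between them is a bypass along a vertical arc. Extend the faces of a state of $y$ across this layer, missing the bypass.

Each new cell embeds in the union of an old cell and the old handle, glued along their band. The handle is an invariant thickening of the band, so this union is tight. ∎

**Lemma 6.** *There is a constant $K$ such that every state $p$ with more than $K$ spots has these properties.*

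*(a) Any two positions $p_s,p_{s'}$ are linked by a chain of positions $p_t$ in which consecutive members have a common destabilization.*

*(b) For a face move to a state $p'$, there is a common spot $s$ with $p_s=p'_s$. For a face move producing an overtwisted cell, some $p_s$ is loose.*

*Proof.* Suppose there are $n$ spots and $m$ strips. Let $d$ be a good arc disjoint from the strips, and remove its bypass.

Along a run of triples containing no surviving spot, the intervals $I_i$ of the new circle decrease, by (1). A triple is interlocked with $d$ precisely when the number of cut points in $I_i$ drops there from two to one. This happens at most once per run. So at least $(n-m)/2$ spots survive.

One application of this count proves the first part of (b). Two applications, to the two halves of the overtwisted disk, prove the second.

For (a), replace $s,s'$ by disjoint parallel copies $d,d'$ off the strips. Two destabilizations commute if their bypasses are disjoint and they do not lie at nearby heights on one edge. Nearness excludes only $O(1)$ spots.

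If $d,d'$ are not interlocked, apply the count twice to find a spot commuting with both. Suppose they are interlocked and no spot commutes with both. Then some strip has a long run of spots, each interlocked with $d$ or $d'$.

Write $d=(P,Q,R)$ and $d'=(x,y,z)$. Disjointness forces the cyclic order $P,z,Q,x,R,y$. Call the successive arcs $\alpha_1=(P,z),\dots,\alpha_6=(y,P)$. A strip segment with ends in different arcs follows an edge of the hexagon
$$\alpha_1\overset{+}{-}\alpha_2\overset{-}{-}\alpha_5\overset{+}{-}\alpha_4\overset{-}{-}\alpha_3\overset{+}{-}\alpha_6\overset{-}{-}\alpha_1,$$
where the signs indicate $R_\pm$.

No segment between the first and last spots of the run has both ends in one $\alpha_j$. Otherwise its interval $I_i$, or the complement of that interval, lies in $\alpha_j$. By (1), the next or the previous spot would then have two points in $\alpha_j$, and would be interlocked with neither arc. So the strip goes around the hexagon many times.

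Each turn contains a segment $uv$ with $u\in\alpha_2$ and $v\in\alpha_5$, and two spots containing it:

- a spot $t$ of the form $(\alpha_1,u,v)$, which is not interlocked with $d$;
- a spot $t'$ of the form $(\alpha_4,v,u)$, which is not interlocked with $d'$.

Choose two turns far from each other and from $d,d'$. Their segments are nested, say $u<u'<v'<v$. Take $t$ from $uv$ and $t'$ from $u'v'$. These are not interlocked, since $u',v'$ both lie in $(u,v)$. The required chain is $d,t,t',d'$. ∎

## 4. States with few destabilizations

A *normal arc* joins distinct edges of a face. A *normal disk* in a 3-cell is bounded by normal arcs and meets each edge at most once.

A set of disk types is *flat* if the types can be realized disjointly and every closed normal surface made from them has Euler characteristic zero. A nonnegative real solution $\Lambda$ of the matching equations is *flat* if its support is flat.

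A state is *$r$-close* to $\Lambda$ if the number of chords of each normal arc type is within $r$ of twice the corresponding arc coordinate of $\Lambda$, and there are at most $r$ other chords.

**Proposition 7.** *Let a state have at most $K$ spots. Subdivide the edges at no more than $K$ integer heights, so as to cut every spot. The state is then $O(1)$-close to a flat normal surface in the subdivided cell structure.*

*Proof.* Cut the strips at the same heights, and let $m$ be their number. By (1), the intervals along each strip are nested.

**Chords.** Discard the $O(1)$ chords with an end near a vertex. No remaining chord has both ends on one edge. Otherwise an innermost such chord would join consecutive crossings $x_i,x_{i+1}$ by an arc of $\Gamma$ missing the rest of the strip. But $I_i$ contains $x_{i+2}$, and its complement contains $x_{i-1}$.

The remaining chords of each arc type therefore form one parallel family. This family matches heights on its two edges by an isometry.

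**Spirals.** There are $O(1)$ parallel families. So, at all but $O(1)$ crossings, the strand and its ten nearest neighbours on each side run parallel across the next $2m$ strips in both directions. Call these crossings *regular*.

From a segment $x_ix_{i+1}$ at a regular crossing, follow the ribbon of $R_\pm$ on the side of $I_i$. Within $m$ steps it meets some strip twice. The segments of one strip in $R_+$ are nested, as are those in $R_-$. At the first repetition the two segments are therefore consecutive in that nesting, and are crossed in the same direction. Going backwards along the two parallel passages shows that the repeated strip is the initial one. So the strand returns at $x_{i+2}$.

The side of $I_i$ is the same side of the oriented strip for all $i$. Thus regular strands spiral around boundaries of normal disks. They change height by exactly one per turn, with a universal handedness.

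Close up each turn by a segment of the strip. Two such curves can meet only if they are parallel, so the disk types that occur can be realized disjointly. Their numbers of turns satisfy the matching equations up to $O(1)$. By Hoffman's error bound for linear systems and rounding in a rational cone, there is an integer solution $F$ within $O(1)$ that uses only these types.

**Euler characteristic.** To fix signs, consider a vertical prism over a convex Euclidean polygon in the handle model, with small cylinders around its edges removed. It has no spots, since the core of a standard Legendrian solid torus does not destabilize inside it.

Over a plane curve, the height of a dividing curve changes by minus the turning of the plane curve, measured in full turns. Going counterclockwise, a strand therefore loses height $1$ per circuit. It loses $\frac12-\alpha$ at a corner of angle $\alpha$, again in full turns.

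The corner is the same local picture in every state. Coorient a disk of one of our types, and measure heights in that direction. Let $c$ denote the height translation along each of its arcs. Then
$$\sum_{\rm arcs}c-\sum_{\rm corners}\left(\tfrac12-\alpha\right)=-1.$$

Sum this over any closed normal surface of these types, with $n_0$ vertices, $n_1$ arcs and $n_2$ disks. Reversing a coorientation does not change $c$, and the two disks along an arc contribute opposite values of $c$. The angles around an edge sum to $1$. We obtain $n_0-n_1+n_2=0$. ∎

Write $F$ as a sum of fundamental surfaces, and discard the summands that meet a given subgraph of weight $k$. This shows:

> The state is also $O(k+1)$-close to a flat surface disjoint from that subgraph. (2)

### Markings

A *marking* of a state consists of points on the edges, with weakly increasing integer heights, and arcs in faces joining these points. Its *type* is the resulting PL graph, with the heights forgotten.

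Draw each face as a round disk with all chords and arcs straight. Make the arcs Legendrian by (F2), using $O(1)$ finger moves if needed to make them nonisolating. Crossings between arcs become vertices. Join the ends to the edges by fixed local pictures.

This gives a *marked position* extending the original one, well defined up to distance $O(1)$. The weight of a subedge is a difference of heights. The weight of an arc is half the number of chords it crosses, plus $O(1)$. Consequently:

> Suppose the state is $r$-close to $\Lambda$, the arcs lie in leaves of $\Lambda$, and heights are given by its transverse measure. Then each arc has weight $O(r+1)$, and each subedge has weight equal to its measure plus $O(r+1)$. (3)

**Lemma 8.** *A marking can be carried through a face move or a reduction, keeping its type and moving the marked position a distance $O(1)$. If an overtwisted cell is produced, the new marked position is loose.*

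*Proof.* For a face move, push the marking off the attaching arc, adding $O(1)$ crossings. For a reduction, slide the marked points away from the heights of the spot; the local principle applies. The move is now disjoint from the marking.

The move changes $O(1)$ chords, and the minimal crossing number of an arc is the number of chords separating its ends. So $O(1)$ bigon removals restore minimal position. The interiors of cells miss the marked graph, which gives the last assertion. ∎

## 5. A second copy of the skeleton

For a normal surface $F$, the first and last disks of each type bound a prism, possibly degenerate. Let $\Pi(F)$ be the union of these prisms. Call the other pieces of the 3-cells the *guts*. Hyperbolicity enters the proof through the following lemma.

**Lemma 9.** *Let $F$ be flat.*

*(a) Some spine is disjoint from $\Pi(F)$.*

*(b) Let $g,g'$ be two such spines. There are sets $V_0,\dots,V_n$, each a disjoint union of handlebodies containing $\Pi(F)$ in its interior, such that consecutive sets are nested and $V_0\cap g=V_n\cap g'=\emptyset$.*

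*Proof.* Every component of $F$ is a torus or Klein bottle. Every component of $\Pi(F)\setminus F$ is an interval bundle whose horizontal boundary maps into $F$. Thus a regular neighbourhood $N$ of $\Pi(F)$ is covered by two open sets, each of whose components has virtually abelian $\pi_1$-image in $N$. Choose $N$ disjoint from the given spines.

The fundamental group of each component of $N$ acts on a tree with virtually abelian vertex stabilizers. It contains no closed surface group of genus at least two. Such a subgroup would be a graph of cyclic groups with infinite edge groups, and so would have Euler characteristic zero.

Compress $\partial N$ inside $N$ as far as possible. We obtain $N=Y\cup\{\text{1-handles}\}$, where $\partial Y$ consists of spheres and tori.

Call a ball, a solid torus, or a nontrivial knot exterior contained in a ball *small*. Since $M$ is irreducible and atoroidal, every sphere or torus bounds a small region.

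The simplicial volume of $M$ is positive. By Gromov's vanishing theorem [Gr], $M$ has no open cover of multiplicity at most three by sets with amenable $\pi_1$-images. This has two consequences.

- Two small regions with disjoint boundaries are nested or disjoint, since they cannot cover $M$.
- Each component of $Y$ lies in the small region bounded by one of its boundary components. Otherwise those disjoint small regions, with the two open sets covering $N$, would give a forbidden cover.

Let $R$ be the union of $N$ and these small regions. It is a regular neighbourhood of $J\cup Z$, where $J$ is a disjoint union of small knot exteriors and $Z$ is a graph. A spine is connected and carries $\pi_1M$. So a spine that misses $N$ also misses $R$.

There is a disjoint union of balls $B$ containing $J$, which can be chosen to miss any one such spine. To see this, compress $\partial J$ in the handlebody exterior of the spine, or in $M$ if no spine is given. Some compressing disk has interior disjoint from $J$. Its neighbourhood, together with the adjacent component of $J$, has sphere boundary. This region is a ball, since otherwise $M$ would be the union of two small regions. Repeat in the complement of the balls already found.

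Any two such unions $B,B'$ are linked by a sequence of unions of balls containing $J$, with consecutive members nested. If their boundaries meet, surger $\partial B$ along an innermost disk of $\partial B'$. A disk inside $B$ splits a ball. A disk outside $B$ creates a spherical shell, and we fill the complementary region that is a ball. Either operation reduces the number of intersection circles. Once the boundaries are disjoint, $B\cup B'$ is a disjoint union of balls containing both.

Make all the spheres in this sequence transverse to $Z$. By uniqueness of regular neighbourhoods, we may assume that they meet $R$ in meridian disks. The sets $V_i=B_i\cup R$ are then disjoint unions of handlebodies, proving (b).

The 1-skeleton of a triangulation of $M\setminus\operatorname{int}V_i$ has exterior obtained from $V_i$ by adding 0-handles and 1-handles. It is therefore a spine, proving (a). ∎

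Call a graph $L$ *large* if $G$ can be isotoped into $N(L)$. This holds whenever $N(L)$ contains a spine. Fix such an isotopy. The satellite of a position of $L$ is then a position of $G$, called its *shadow*. For $L=G$ we use the identity.

**Proposition 10.** *Every state with at most $K$ spots has a marking by disjoint arcs that contains a large subgraph of weight $O(1)$. The type belongs to a computable finite set.*

*Proof.* Take $F$ from Proposition 7 and mark the boundaries of the first and last disks of each type. Let $L$ consist of the edges of the guts. Each is a marked arc, or a subedge whose interior misses $F$. So $w_L=O(1)$ by (3).

By Lemma 9(a), the guts contain a spine, which can be pushed into $N(L)$. There are finitely many types of marking, and integer linear programming decides which arise from flat surfaces. ∎

We call such a marking, with its subgraph $L$, a *frame*.

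**Proposition 11.** *Let $L,L'$ be large subgraphs of a graph. If a position has $w_{L\cup L'}\le k$, then its two shadows are joined below $C(k+1)$, whatever the other weights are.*

*Proof.* Take disjoint copies $g\subset N(L)$ and $g'\subset N(L')$ of $G$. Realize them simultaneously by Lemma 2. They have weight $O(k+1)$, and lie within distance $O(1)$ of the two shadows.

Extend this position in any way to the 1-skeleton of a triangulation containing $g\cup g'$. If the extension is loose, we are done. Otherwise destabilize as long as possible. The resulting states have no spots.

By (2), such a state is $O(k+1)$-close to a flat surface $F$ disjoint from $g\cup g'$. Mark the first and last disks of each type. By (3), all edges of the guts have weight $O(k+1)$.

Take $V_0,\dots,V_n$ from Lemma 9. Subdivide so that they are subcomplexes, and let $T$ be the 1-skeleton. Let $s_i$ be the part of $T$ outside $\operatorname{int}V_i$. In the sequence of spines
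$$g,\ s_0,\ \dots,\ s_n,\ g',$$
consecutive members are nested, and all lie in the guts. By Lemma 2, the marked position extends to a position $z$ of $T$ in which each of them has weight $O(k+1)$.

For each spine $s$ in the sequence, Lemma 3(a) gives an extension $z_s$ of $z|s$ to $T$ with *total* weight $O(k+1)$. Consecutive extensions agree on the smaller spine. By Lemma 3(b), they are joined below $C(k+1)$.

Restricting to $g$ joins $z|g$ to $z_{g'}|g$. Lemma 4 joins the latter to $z_{g'}|g'=z|g'$. ∎

## 6. Unwinding

A real solution $\Lambda$ gives a measured lamination: foliate a prism for each disk type, and split open the singular leaves. This lamination has finitely many components, each a family of parallel compact leaves or a minimal set with noncompact leaves [MS].

Outside a compact set, each completed complementary region is an interval bundle. A *monogon* is a properly embedded half-plane in such a region whose end is a union of interval fibres.

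We use the theorem of Gabai and Oertel [GO] in this form. Suppose a closed orientable 3-manifold contains a nonempty lamination with no compact leaves, whose completed complementary regions are irreducible and contain no compressing disks or monogons. Then its universal cover is $\mathbb R^3$.

**Lemma 12.** *Let $\Lambda\ne0$ be flat and lie in the interior of a handlebody $V$. Then its complement in $V$ contains a monogon, or a disk whose boundary $c$ is essential in a boundary leaf. In the second case, either the leaf is a torus, or every component of the leaf cut along $c$ is noncompact.*

*Proof.* Suppose neither kind of disk exists. Choose a handlebody $V'\subset V$ that meets $\Lambda$ and whose boundary misses $\Lambda$. Minimize first the number of components of $\Lambda$ inside it, and then its genus.

Then $\partial V'$ is incompressible in $V'\setminus\Lambda$. After capping $\partial V'$ if it is a sphere, the complementary regions are irreducible.

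If $V'$ contains no compact leaf, put $R=V'$. Otherwise its compact leaves are tori, which compress in $V'$. An innermost disk argument gives a complementary region $R$ of the compact leaves in which a boundary leaf compresses. By assumption, $R$ must contain other leaves.

Cap the spherical boundary of $R$, if present, and double along any remaining boundary. The result is $S^3$ or is reducible. Yet the noncompact leaves in it satisfy the hypotheses of Gabai and Oertel, because we doubled along surfaces incompressible in their complement. This is a contradiction.

Finally, suppose $c$ cuts a compact surface $S$ from a noncompact boundary leaf. Then $S$ has positive genus. The leaf lies in a minimal set, so it accumulates on itself and contains two disjoint parallel copies of $S$. A nearby nonsingular leaf therefore contains a compact connected surface of genus at least two.

The presence of that surface is expressed by finitely many rational linear equations and inequalities in the coordinates and a starting height. It therefore also occurs in a rational solution with the same support, contradicting flatness. ∎

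**Proposition 13.** *Fix a cell structure, a spine $g$ in its 1-skeleton, and an energy $E=\sum\mu_ew_e$ with positive rational coefficients. Given $k$ and a rational $\varepsilon>0$, one can compute $E_0$ with the following property. Every position $x$ with $w_g(x)\le k$ is joined to a position with $E\le E_0$ by a path on which*
$$w_g\le k\qquad\text{and}\qquad E\le(1+\varepsilon)E(x).$$

*Proof.* It suffices to lower $E=E(x)$ by such a path whenever $E$ is large. We may assume that $x$ is neither loose nor destabilizable. By (2), a state of $x$ is $O(k+1)$-close to a flat surface disjoint from $g$.

The flat real solutions of energy one that miss $g$ form a compact rational polyhedron $Q$. Fix $\Lambda\in Q$. We find $\eta>0$ such that the energy can be lowered whenever the state is $\eta E$-close to $E\Lambda$ and $E$ is large.

We choose, in order, a disk $D$, an integer $n$, a small rational $\theta$, and $\eta$. A quantity or edge weight is *light* if it is $O(\eta E+1)$, where the constant may depend on all choices before $\eta$.

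**A ball of small weight.** Take $D$ from Lemma 12, applied in the exterior of $g$. A *gap* is a complementary interval of $\Lambda$ on an edge. If $D$ is a monogon, truncate it and adjust its end to be a gap. We can arrange that an infinite path of distinct gaps, joined by rectangles in faces, leads from this gap away from $D$.

The leaves meet the 3-cells in disks, called *plaques*, which cut the complement of $\Lambda$ into pieces. Let $Z$ be a finite union of pieces containing a neighbourhood of $D$. If the leaf through $\partial D$ is a torus, include all pieces along it. Each plaque bounding $Z$ has a collar of transverse measure $\theta$, lying outside $Z$.

*In the monogon case*, mark the boundaries of the outer plaques of these collars. Extending $D$ across the collars gives a disk bounded by a path in the outer plaques and one subedge $a_0$. This subedge is the final gap together with its two collars. Let $U$ be a thin ball around this disk, with the same equator.

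The next $n$ gaps give subedges $a_1,\dots,a_n$ of measure $2\theta$. Consecutive ones are opposite sides of rectangles in faces. Mark the other two sides of these rectangles, which lie in leaves.

*In the compressing disk case*, mark both the inner and the outer plaques. Let $A=c\times[-1,1]$ be a thin annulus in the leaf, and set
$$U=(D\times[-1,1])\cup(A\times[0,\theta]).$$
Choose an arc across $A$, through a point $o\in c$, with ends $o_\pm$. Put $a_\pm=o_\pm\times[0,\theta]$.

If the leaf is noncompact, Lemma 12 gives edge paths in it starting from each of $o_\pm$, avoiding $\operatorname{int}A$, and passing through $n$ distinct points of the original 1-skeleton. Mark the tops and bottoms of the rectangles of measure $\theta$ over these paths.

*In both cases*, take $\theta$ small enough that the vertical sides of these rectangles contain no other marked points and are distinct along each path. Add a cell structure on $U$ containing all the curves just described. In the second case take it to be a product on the collar. Do not subdivide $a_0$ or $a_\pm$. Realize the new edges by Lemma 2.

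Call the resulting graph $X'$. Let $X$ be $X'$ without its edges in $\operatorname{int}U$.

By (3), edges lying in plaques are light. In the second case, so are edges lying in $Z$. Every edge in $U$ has weight at most $C\theta E$ plus a light term, where $C$ is independent of $n$ and $\theta$.

By Lemma 3, any sequence of destabilizations of $X$ lifts to a path in $P(X')$ that raises the original energy by at most
$$C_0\theta E+\text{a light term}. \tag{4}$$
Here $C_0$ is independent of $n$ and $\theta$. The final weight inside $U$ can be taken linear in the final weight on $\partial U$. If the position of $X$ is loose, the same bound lets us reach a loose position of $X'$, and we are done. So assume it is not loose.

**One vertical edge destabilizes until it is light.** In the monogon case, apply Lemma 1 to $a_0$ and the extended disk.

In the second case, temporarily retain the light circle $c\times\{0\}$ and the light arc from $o_-$ to $o_+$ at level $0$. Make the annulus $c\times[0,\theta]$ convex. It has no closed dividing curve, since its union with $D$ is a disk and the position of $X$ is not loose. Its boundary is light, so its number of dividing arcs is light.

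There is therefore an embedded arc from $o\times\{\theta\}$ to $o\times\{0\}$ with a light number of crossings. It may spiral many times around the annulus. Make it Legendrian, and continue it at level $0$ to $o_+$ or to $o_-$. Now forget the retained circle and the unused half of the retained arc. This gives two alternative arcs $b_\pm$.

Each $b_\pm$ is boundary parallel in $U$. It is thus parallel to $a_\pm$ preceded by a light arc at level $\theta$. Its twisting relative to the surfaces on which we drew it is light.

The reflection of the factor $[-1,1]$ reverses the orientation of $U$ and exchanges the two arcs. Hence their surface framings differ from the framings of the parallelism disks by $j+O(1)$ and $-j+O(1)$, for some integer $j$. One of the two arcs therefore has weight bounded above by a light quantity. Stabilize it if its weight is negative. Lemma 1 now makes the corresponding edge $a_\pm$ light.

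**Propagation.** If a rectangle has light top and bottom and one light vertical side, Lemma 1 makes its other vertical side light.

For a monogon or a noncompact leaf, we thus make $n$ original subedges light. This lowers the energy by at least $n\theta E\min\mu_e$, up to a light term. Choose $n$ with $n\min\mu_e>C_0+1$. The gain then exceeds the cost (4).

For a torus leaf, the complement of $A$ is connected. We make all vertical edges over it light. Every edge of $\partial U$ is then light, so $U$ can be refilled with light weight. The energy falls by at least $\theta E\min\mu_e$, up to a light term.

Choose $\theta$ also with $C_0\theta<\varepsilon/2$. Finally choose $\eta$ small and $E$ large, so that all light terms are negligible compared with these gains and with $\varepsilon E/2$. The edges of $g$ have not been changed.

**Effectivity.** The energy estimate uses only finite PL data, and finitely many rational linear conditions on the coordinates of $\Lambda$ and the marked heights. The number $\eta$ depends only on the PL data and $\theta$. So the same data and the same $\eta$ work at rational points arbitrarily near $\Lambda$.

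Enumerate such rational data until the open balls of radius $\eta/2$, measured as in the definition of closeness, cover $Q$. Covering is decidable by linear programming, and the search ends by compactness. The finitely many data found determine $E_0$. ∎

## 7. The stabilization bound and the algorithm

**Theorem C.** *One can compute integers $W_0\le W_1$ such that:*

1. *every component of $P(G)$ contains a position of weight at most $W_0$;*
2. *two positions of weight at most $W_0$ in the same component are joined below $W_1$.*

*Proof.* Take $K$ from Lemma 6, and call a state *critical* if it has at most $K$ spots. For each critical state $p$, choose a frame, and let $f(p)$ be its shadow. It has weight $O(1)$. Destabilizing as long as possible and passing to this shadow proves (1).

We need one comparison. Suppose a critical state $p$ also has a marking of one of the frame types, with $w_L\le k$. Overlay this marking with its chosen frame. There are finitely many types of overlay, so Proposition 11 gives:

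> The shadow of the marking is joined to $f(p)$ below $C(k+1)$. (5)

We will take $W_0$ sufficiently large. By Proposition 11 with $L'=G$, we can then choose $W_1\ge W_0$ so that every critical state $p$ of weight at most $W_0$ is joined to $f(p)$ below $W_1$.

For a position of weight at most $W_0$, let $\rho$ be its component in the subgraph of weight at most $W_1$. We extend $\rho$ to all positions by induction on weight, maintaining two properties:

- **(A)** Adjacent positions have the same value. In particular, all loose positions have one value, written $\bot$.
- **(B)** Every critical state satisfies $\rho(p)=\rho(f(p))$.

Both hold up to weight $W_0$, and (A) in all weights proves (2). Assume that they hold below some $W>W_0$.

**Claim.** *If $p$ is critical of weight $W$ and $s$ is a spot, then $\rho(p_s)=\rho(f(p))$.*

Let $\delta>0$ be a small rational constant, fixed below. Starting with $s$, reduce spots successively, at most $\lceil\delta W\rceil$ times. Carry along the frame of $p$ by Lemma 8.

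Its large subgraph $L$ has weight at most $C\delta W+O(1)$ throughout, and consecutive shadows are at distance $O(1)$. For small $\delta$, (A) shows that all these shadows have value $\rho(f(p))$. All positions reached have value $\rho(p_s)$. It remains to show that the last position and its shadow have the same value.

If an overtwisted cell appears, both are loose. If we reach a state with no spots, use (B) and (5).

Otherwise we complete all the reductions, and the weight on $G$ is at most $(1-\delta)W$. Regard the marked graph as the 1-skeleton of a new cell structure. If its position is loose, we are done. If not, destabilize it as long as possible, which changes neither of the two values.

Proposition 10 now gives a second marking, with a large subgraph $L'$ of weight $O(1)$. The possible types form a finite set *independent of $\delta$*. By Proposition 11, the shadows of $L$ and $L'$ are joined below $C'\delta W+O(1)$.

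Fix $\delta$ so that this bound, and those used earlier in the claim, are below $W$ for large $W$. The two shadows then have the same value.

Let $g\subset N(L')$ be the copy of $G$ giving the second shadow. By Lemma 2, extend to a triangulation containing the marked graph and $g$, with $w_g=O(1)$ and total weight at most $C''W$.

Define an energy with coefficient $1$ on the subedges of $G$ and $\delta/(2C'')$ on the other edges. Then $E\le(1-\delta/2)W$. Apply Proposition 13 with $\varepsilon=\delta/2$. Along the resulting path, $w_G\le E<W$ and $w_g=O(1)$. By (A), the restrictions to $G$ and to $g$ each keep their value.

At the end of the path, all weights are bounded independently of $W$. Lemma 4 joins the two restrictions below a constant. Taking $W_0$ above all these constants proves the claim.

**Completing the induction.** For a state $p$ of weight $W$, define $v(p)$ as follows. If $p$ is critical, put $v(p)=\rho(f(p))$. Otherwise let $v(p)$ be the common value of the $\rho(p_s)$, which exists by Lemma 6(a). By the claim, in both cases
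$$v(p)=\rho(p_s)\quad\text{for every spot }s. \tag{6}$$

The value $v$ is unchanged by a face move between states. If both states are critical, this follows from Lemma 8 and (5). If either is not, it follows from Lemma 6(b) and (6).

If a face move from $p$ produces an overtwisted cell, then $v(p)=\bot$. For critical $p$ use Lemma 8, and otherwise use Lemma 6(b).

By (F3), $v$ therefore depends only on the position, and equals $\bot$ on loose states. Define $\rho=v$ on non-loose positions of weight $W$, and $\rho=\bot$ on loose ones. Property (B) holds by definition.

For (A), let $x$ of weight $W$ be a stabilization of $y$. If $y$ is loose, so is $x$. Otherwise Lemma 5 and (6) give $\rho(x)=\rho(y)$. ∎

*Proof of Theorem A.* Compute $W_0$ and $W_1$. List the states of weight at most $W_1$. These are the finitely many systems of chord diagrams for which every cell has a connected dividing set.

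By (F3), face moves determine which states are loose and which non-loose states have the same position. By Lemma 5, reductions give all remaining adjacencies. We can therefore compute the components of the subgraph of $P(G)$ of weight at most $W_1$.

Output one state from each component that contains a position of weight at most $W_0$ and no loose position. By Theorem C, these correspond bijectively to the tight isotopy classes. ∎

*Proof of Corollary B.* A tight structure exists exactly when the list is nonempty.

Subdivide the faces of each listed state by Legendrian arcs until each has one chord. This gives a contact cell decomposition, and hence a supporting open book [Gi2].

Two open books support isotopic contact structures if and only if they have a common positive stabilization, up to isotopy [Gi2, BHH, LV]. A contact structure is overtwisted if and only if some supporting open book is not right-veering [HKM].

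Given an open book, run two searches in parallel. The first looks for a common stabilization with an open book on the list. The second looks for a common stabilization with an open book that sends some arc to the left. Exactly one search ends. It decides tightness and, in the tight case, identifies the isotopy class. ∎
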